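\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[subsection]{Hypothesis}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\XX}{\mathbb X}
\newcommand{\AAA}{\mathbb A}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\bfe}{\mathbf e}
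\newcommand{\bff}{\mathbf f}
\newcommand{\bfh}{\mathbf h}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Isog}{\mathrm{Isog}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Special cycles on unitary Shimura varieties mod $p$\\ of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field in which a prime $p$ is inert, and let $E_0$ be an imaginary quadratic field in which $p$ splits. Helm, Tian, and Xiao conjectured that every weight space in the generic cohomology of a mod $p$ unitary Shimura variety for $E_0F/F$ is generated by cycles fibered over a Shimura variety of another signature. We prove this for every rank, signature, weight, and coefficient system, in a form which only requires the Satake parameters to be distinct. One clause of their conjecture, the generic smoothness of the fibrations, must be removed: we show that it is false. As an application, we prove the Tate conjecture in all codimensions for a family of unitary Shimura varieties of every even dimension, at a set of inert primes of relative density one.
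\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Special fibers of Shimura varieties are among the few varieties over finite fields on which the Tate conjecture can be tested in high codimension. The Langlands correspondence predicts the eigenvalues of Frobenius on their cohomology, and $p$-isogenies supply cycles which have no counterpart in characteristic zero.

Helm \cite{He} showed that such cycles link unitary Shimura varieties of different signatures, and Tian and Xiao \cite{TX} used them to produce Tate classes on quaternionic Shimura varieties. Helm, Tian, and Xiao \cite{HTX} proved that the supersingular locus accounts for the generic Tate classes for $G(U(1,n-1)\times U(n-1,1))$. They conjectured an analogous statement for all signatures and for \emph{all} weight spaces of the cohomology, the Tate classes being those of central weight.

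The case of central weight was treated by Xiao and Zhu \cite{XZ}, for much more general groups, by means of the geometric Satake equivalence; see \cite{vdH} for ramified primes. For the other weights, Xiao and Zhu classified the relevant components of Rapoport--Zink spaces. Related cohomological results have been obtained from categorical forms of the local Langlands correspondence. Yang and Zhu \cite{YZ} split the sufficiently generic part along Newton strata, and van Hoften and Sempliner \cite{vHS} realize parts of the cohomology of one Shimura variety as direct summands in that of another. To our knowledge, the conjecture itself has not been established for non-central weights beyond rank two.

In this paper we settle it. Let $F$ be a totally real field of degree $f\geq2$ in which $p$ is inert, and put $q=p^f$. Let $E_0$ be an imaginary quadratic field in which $p$ splits, let $E=E_0F$, and let $D$ be a division algebra of degree $n\geq 2$ over $E$, split above $p$, with an involution of the second kind. For a signature $a=(a_1,\dots,a_f)$, let $\Sh_a$ be the fiber over $\FF_q$ of the Shimura variety for $G(\prod_i U(a_i,n-a_i))$ with hyperspecial level at $p$. It is smooth and projective of dimension $d(a)=\sum_i a_i(n-a_i)$. Its cohomology is governed by the representation
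\[
r_a=\textstyle\bigotimes_{i=1}^f\wedge^{a_i}\mathrm{Std}
\]
of $\GL_n$. Let $\lambda=(\lambda_1\geq\dots\geq\lambda_n)$ be a dominant weight of $r_a$, of multiplicity $m_\lambda(a)$. It is the highest weight of $r_b$, where $b=b(\lambda)$ is given by $b_i=\#\{j:\lambda_j\geq i\}$.

Fix a prime $\ell\neq p$, a coefficient system $\cL_\xi$, and the finite part $\pi$ of a cohomological automorphic representation with cuspidal base change to $\GL_n(\AAA_E)\times\AAA_{E_0}^\times$. Write $H_a$ for the $\pi$-isotypic part of $H^{d(a)}\big(\Sh_{a,\Fpb},\cL_\xi(\frac{d(a)}2)\big)$.

\begin{theorem}\label{T:intro}
There are $m_\lambda(a)$ correspondences
\[
\Sh_b\longleftarrow Y_j\longrightarrow \Sh_a
\]
over $\FF_q$, of dimension $\frac12(d(a)+d(b))$, which parametrize $p$-isogenies and are birational onto their images in $\Sh_a$, with the following property. If the Satake parameters of $\pi$ at $p$ are distinct, then Frobenius is semisimple on $H_a$, there are canonical decompositions $H_a=\bigoplus_\lambda H_a^\lambda$, and
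\[
\textstyle\sum_j Y_j\colon\ (H_b^\lambda)^{\oplus m_\lambda(a)}\longrightarrow H_a^\lambda
\]
is an isomorphism. If the parameters are generic in the sense of \cite{HTX}, then $H_a^\lambda$ is the sum of the Frobenius eigenspaces belonging to the Weyl orbit of $\lambda$.
\end{theorem}

A more precise form is Theorem~\ref{T:main}. It gives every assertion of \cite[Conjecture~2.12]{HTX} except the generic smoothness of $Y_j\to\Sh_b$. The equality of automorphic multiplicities, which is a hypothesis there, becomes a conclusion. The remaining assertion cannot be proved.

\begin{theorem}\label{T:smooth}
One can choose the $Y_j$ to be generically smooth over $\Sh_b$, if the maps to $\Sh_a$ are only required to be generically injective. It is not always possible to have both generic smoothness and birationality: this fails for $f=2$, $n=4$, $a=(2,2)$, and $\lambda=(2,1,1,0)$.
\end{theorem}

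The following application concerns the whole cohomology, and has no hypothesis on automorphic representations.

\begin{theorem}\label{T:Tate}
Let $f=2$ and $a=(1,n-1)$. Suppose that $D_w$ is a division algebra at a place $w$ of $E$ above a prime split in $E_0$, and fix a level containing $\cO_{D_w}^\times$. Let $p$ run through the primes inert in $F$ and split in $E_0$. Outside a set of density zero, $\Sh_a$ satisfies the Tate conjecture in every codimension over every finite extension of $\FF_{p^2}$, and Frobenius is semisimple on $H^*(\Sh_{a,\Fpb},\Qlb)$.
\end{theorem}

We do not prove the Tate conjecture at every prime. When a non-central weight happens to give a root of unity, there are further Tate classes, and our cycles do not account for them.

The proof in \cite{HTX} rests on computing an intersection matrix. We avoid this computation. A dimension count filters $H_a$ by Newton strata and bounds each graded piece from above. For the matching lower bound we treat all signatures at once. Dividing by subgroups $\alpha_p$ gives correspondences satisfying the relations of the loop algebra $\mathfrak{sl}_f[t,t^{-1}]$. We show that the constituents of $\bigoplus_aH_a$ are evaluation modules whose evaluation points are the Satake parameters. When these are distinct, the constituents have exactly the required dimensions.

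This use of a Lie algebra is modeled on the constructions of Ginzburg \cite{Gi} and Nakajima \cite{Na}, and on geometric skew Howe duality \cite{CKL}. On $\ell$-adic cohomology such an action is implicit in \cite{XZ}, and our identification of the evaluation points plays the role of the ``$S=T$'' theorem of \cite{XZ,Wu}. From these works we use only the classification of components in Theorem~\ref{T:RZ}.

The paper is organized as follows. Section~\ref{S:statement} contains the notation and the main theorem. In Section~\ref{S:cycles} we construct the $Y_j$ and show that all isogeny correspondences factor through them. Section~\ref{S:loop} establishes the relations among the elementary correspondences, and Section~\ref{S:ordinary} compares them with the Hecke operators at $p$. The main theorem is proved in Section~\ref{S:proof}. Sections~\ref{S:counter} and~\ref{S:Tate} contain the counterexample and the application.

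\section{The conjecture of Helm, Tian, and Xiao}\label{S:statement}

\subsection{Notation}
We use the moduli spaces of \cite[\S\S2.1--2.3]{HTX}. Indices of signatures are taken modulo $f$. Let $\cA$ be the set of all $a\in\{0,\dots,n\}^{\ZZ/f\ZZ}$ whose sum $|a|$ equals that of the signature we start with. By \cite[Lemma~2.9]{HTX}, each $a\in\cA$ has a Shimura datum, and these all have the same group $G(\AAA^\infty)$. Fix a neat level $K=K^pK_p$. We have $G(\QQ_p)=\QQ_p^\times\times\GL_n(\QQ_q)$. Put $X_a=\Sh_{a,\Fpb}$ and $\cO=\ZZ_q$.

We write $A$ for a point of $\Sh_a$, that is, an abelian scheme with $\cO_D$-action, prime-to-$p$ polarization, and level structure. Write $p=\mathfrak p\bar{\mathfrak p}$ in $E$. Then $A[\mathfrak p^\infty]=\cG^n$ for a $p$-divisible group $\cG=\cG(A)$ of height $nf$ with an action of $\cO$. Its covariant Dieudonn\'e crystal gives exact sequences
\[
0\longrightarrow\omega_i\longrightarrow\cD_i\longrightarrow\Lie_i\longrightarrow0\qquad(i\in\ZZ/f\ZZ)
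\]
of bundles of ranks $a_i$, $n$, and $n-a_i$. There are maps $F\colon\cD_i^{(p)}\to\cD_{i+1}$ and $V\colon\cD_{i+1}\to\cD_i^{(p)}$ with $\Ker F=\im V=\omega_i^{(p)}$ and $\Ker V=\im F$. Over a perfect field, the Dieudonn\'e module is $M=\bigoplus_i M_i$, and $\omega_i=VM_{i+1}/pM_i$. By Serre--Tate and Grothendieck--Messing theory, first order deformations of $A$ correspond to arbitrary lifts of the $\omega_i$.

\subsection{Cohomology}
Fix $\sqrt p\in\Qlb$ and an irreducible algebraic representation $\xi$ of $G$, and put
\[
\mathbf H_a=H^{d(a)}_{\mathrm{et}}\big(X_a,\cL_\xi(\tfrac{d(a)}2)\big).
\]
This is a semisimple Hecke module. For an irreducible representation $\pi=\pi^p\otimes\pi_p$ of $G(\AAA^\infty)$ with $\pi^K\neq0$, let $H_a\subseteq\mathbf H_a$ be the $(\pi^p)^{K^p}$-isotypic part, and put $H=\bigoplus_{a\in\cA}H_a$.

\begin{hypothesis}\label{H:p}
The spherical Hecke algebra of $G(\QQ_p)$ acts on $H$ through a single character.
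\end{hypothesis}

This holds when $\pi$ has cuspidal base change, by strong multiplicity one; see \cite[Lemma~4.17]{HTX}, whose proof does not use $f=2$.

Let $T^{(r)}$ be the Hecke correspondence which, in characteristic zero, divides $\cG$ by its $\cO$-stable subgroups of order $q^r$ killed by $p$. Define $s_1,\dots,s_n$ by the following identity of operators on $H$:
\begin{equation}\label{E:Satake}
\sum_{r=0}^n q^{-r(n-r)/2}\,T^{(r)}u^r=\prod_{j=1}^n(1+s_ju).
\end{equation}
These are the Satake parameters, up to a simultaneous inversion which depends on conventions. For $\nu\in\ZZ^n$, put $s^\nu=\prod_j s_j^{\nu_j}$.

\subsection{Kottwitz's theorem}
Suppose that $\pi$ has cuspidal base change. By \cite{Ko}, in the form of \cite[Theorem~2.6]{HTX}, the multiset of eigenvalues of the geometric Frobenius $\Frob_q$ on $H_a$ is
\begin{equation}\label{E:Kottwitz}
[H_a]=\kappa_a\sum_\lambda m_\lambda(a)\,O_\lambda,\qquad O_\lambda=\sum_{\nu\in S_n\lambda}[\chi\alpha^\nu].
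\end{equation}
Here $\lambda$ runs through the dominant weights, $\alpha=(\alpha_j)$ is $s$ or $s^{-1}$, the constant $\chi$ does not depend on $a$, and $\kappa_a\geq0$ is a fixed multiple of the automorphic multiplicity of $\pi$ for the signature $a$.

We call $\pi$ \emph{generic for $a$} if distinct weights $\nu$ of $r_a$ give distinct numbers $\alpha^\nu$. This is implied by the genericity assumption of \cite{HTX}. We write $H_a^{\Frob=\lambda}$ for the sum of the generalized eigenspaces of $\Frob_q$ with eigenvalues in $O_\lambda$.

\subsection{Isogenies}
Let $\Isog(a,a')$ be the moduli space over $\FF_q$ of triples $(A,A',\phi)$, where $A$ is a point of $\Sh_a$, $A'$ is a point of $\Sh_{a'}$, and $\phi\colon A\to A'$ is an $\cO_D$-linear $p$-power quasi-isogeny preserving the polarizations and the level structures. It is an increasing union of schemes finite and unramified over $\Sh_a\times\Sh_{a'}$.

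The $\bar{\mathfrak p}$-part of $\phi$ is determined by duality. So a point amounts to $A$ together with an $\cO$-linear quasi-isogeny from $\cG(A)$ to a group of signature $a'$. The quasi-isogeny $\phi$ identifies the two pullbacks of $\cL_\xi$. Replacing $\phi$ by an isogeny $p^N\phi$ changes this identification by a scalar.

\begin{theorem}\label{T:main}
Let $a\in\cA$, let $\lambda$ be a dominant weight of $r_a$, and put $b=b(\lambda)$. There are reduced projective subschemes $Y_j\subset\Isog(b,a)$, for $1\leq j\leq m_\lambda(a)$, of pure dimension $\frac12(d(a)+d(b))$ and equivariant for the prime-to-$p$ Hecke correspondences, with the following properties.
\begin{enumerate}
\item The map $Y_j\to\Sh_a$ is birational onto its image, and the union of these images is the closure of the Newton stratum of $\lambda$. The map $Y_j\to\Sh_b$ is surjective, with generic fibers of dimension $\frac12(d(a)-d(b))$.
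\item Assume Hypothesis~\ref{H:p}, and suppose that $s_1,\dots,s_n$ are distinct. Then $H$ has a canonical decomposition $\bigoplus_{a,\lambda}H_a^\lambda$, and $\sum_jY_j$ is an isomorphism $(H_b^\lambda)^{\oplus m_\lambda(a)}\to H_a^\lambda$. Frobenius acts semisimply on $H_a^\lambda$, with eigenvalues among the $c\,s^\nu$ for $\nu\in S_n\lambda$, where $c$ is a value of the central character of $\pi_p$.
\item If moreover $\pi$ has cuspidal base change and is generic for $a$, then $H_a^\lambda=H_a^{\Frob=\lambda}$, $H_b^\lambda=H_b^{\Frob=\lambda}$, and $\kappa_a=\kappa_b$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $d(a)>0$, every root is a difference of two weights of $r_a$, so genericity implies that the $s_j$ are distinct. If $d(a)=0$, our construction gives a single $Y_1$, which is the graph of a bijection. So in all cases we obtain the isomorphism of \cite[Conjecture~2.12(4)]{HTX}.
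\end{remark}

\section{Cycles on Newton strata}\label{S:cycles}

\subsection{Rapoport--Zink spaces}
For $0\leq k\leq f$, let $\XX_k$ be the $p$-divisible group over $\FF_q$ whose Dieudonn\'e module has a basis $m_i\in M_i$ with $Vm_{i+1}=m_i$ for $1\leq i\leq k$ and $Vm_{i+1}=pm_i$ for $k<i\leq f$. It has dimension $f-k$, and $\omega_i\neq0$ exactly for $1\leq i\leq k$.

Isogeny classes of our groups $\cG$ are given by Newton points $\nu=(\nu_1\geq\dots\geq\nu_n)\in\QQ^n$. We normalize these so that $\XX_k$ contributes the entry $k$, and we order them by dominance. For an integral Newton point $\lambda$, put
\[
n_k=\#\{j:\lambda_j=k\},\qquad\XX_\lambda=\bigoplus_k\XX_k^{n_k},\qquad J=\prod_k\GL_{n_k}(\QQ_q),\qquad J_0=\prod_k\GL_{n_k}(\cO).
\]
Then $\XX_\lambda$ has signature $b(\lambda)$. Over any algebraically closed field, $J$ is its group of self-quasi-isogenies and $J_0$ is its group of automorphisms.

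Let $X_a^\nu\subseteq X_a$ be the Newton stratum. Let $\RZ_a(\nu)$ be the reduced Rapoport--Zink space of quasi-isogenies from a fixed group with Newton point $\nu$ to groups of signature $a$. For $\nu=\lambda$ we take the fixed group to be $\XX_\lambda$, so that $\RZ_a(\lambda)$ is defined over $\FF_q$. We need the following known results.

\begin{theorem}\label{T:RZ}
\begin{enumerate}
\item \textup{(Hamacher \cite[Theorems~1.1 and~1.2]{Ha})} The stratum $X_a^\nu$ is empty unless $\nu$ is dominated by the highest weight of $r_a$. If non-empty, it is equidimensional, and
\[
\dim X_a^\nu=\tfrac12\big(d(a)+\langle2\rho,\nu\rangle-\mathrm{def}(\nu)\big),\qquad
\dim\RZ_a(\nu)=\tfrac12\big(d(a)-\langle2\rho,\nu\rangle-\mathrm{def}(\nu)\big).
\]
Here $\langle2\rho,\nu\rangle=\sum_{j<j'}(\nu_j-\nu_{j'})$, and the defect $\mathrm{def}(\nu)\geq0$ vanishes if and only if $\nu$ is integral.
\item \textup{(Xiao--Zhu \cite[\S1.2]{XZ}; see also \cite{HZZ})} If $\lambda$ is a dominant weight of $r_a$, then $\RZ_a(\lambda)$ is equidimensional. Its geometric irreducible components form $m_\lambda(a)$ orbits under $J$, their stabilizers are conjugate to $J_0$, and they are defined over $\FF_q$.
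\end{enumerate}
\end{theorem}

The last assertion is read off from the construction in \cite[\S1.2]{XZ}: a representative of each orbit is cut out by Schubert cells and Satake cycles, which are defined over the splitting field $\FF_q$.

Note that $\langle2\rho,\lambda\rangle=d(b)$ for $b=b(\lambda)$. So $\RZ_b(\lambda)=J/J_0$ is discrete. The stratum $X_b^\lambda$, which is the $\mu$-ordinary locus, is open and dense in $X_b$, and all of its geometric points have $p$-divisible group $\XX_\lambda$.

\subsection{Correspondences}\label{S:corr}
The part of $\Isog(a,a')_{\Fpb}$ with Newton point $\nu$ maps to $X_a^\nu$ with fibers $\RZ_{a'}(\nu)$. Its dimension is therefore $\frac12(d(a)+d(a'))-\mathrm{def}(\nu)$. Let $\cC(a,a')$ be the Chow group of $\Isog(a,a')_{\Fpb}$ in dimension $\frac12(d(a)+d(a'))$, with coefficients in $\Qlb$. It has as a basis the irreducible subvarieties of that dimension. Each of these has an integral generic Newton point, which we call its \emph{type}.

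We compose correspondences by the refined intersection product over the smooth variety in the middle, followed by pushforward along the composition of quasi-isogenies \cite[Chapters~8 and~16]{Fu}. This gives maps $\cC(a',a'')\times\cC(a,a')\to\cC(a,a'')$. An element of $\cC(a,a')$ induces a map $\mathbf H_a\to\mathbf H_{a'}$: one pulls back, applies $\phi$, caps with the cycle class, and pushes forward. This action is compatible with composition, and the transpose $C^t$ is adjoint to $C$ under Poincar\'e duality.

\subsection{The cycles $Y_j$}
Fix $\lambda$ and $b=b(\lambda)$. Choose representatives $Z_j=Z_j^{a}$ of the $J$-orbits of components of $\RZ_a(\lambda)$, each with stabilizer $J_0$. Let $B$ be a geometric generic point of $\Sh_b$. An isomorphism $\XX_\lambda\simeq\cG(B)$ identifies the reduced fiber of $\Isog(b,a)$ over $B$ with $\RZ_a(\lambda)$. The image $Z_j(B)$ of $Z_j$ does not depend on this isomorphism. As $Z_j$ is defined over $\FF_q$, the subset $Z_j(B)$ is Galois stable, so it descends to the generic fiber.

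Let $Y_j=Y_j^{\lambda,a}$ be the reduced closure of these subsets, as $B$ runs through the generic points of $\Sh_b$. It has pure dimension $\frac12(d(a)+d(b))$. Its formation commutes with the \'etale maps which define the prime-to-$p$ Hecke correspondences. We are still free to replace $Z_j$ by $zZ_j$, with $z$ in the center of $J$.

\begin{proposition}\label{P:geometry}
The map $Y_j\to\Sh_a$ is generically injective, and the union of the images is the closure of the Newton stratum of $\lambda$. For a suitable central translate of $Z_j$, this map is birational onto its image. For another, the map $Y_j\to\Sh_b$ is generically smooth.
\end{proposition}

\begin{proof}
The map is generically finite because $\RZ_b(\lambda)$ is discrete. Let $(B,A,\phi)$ and $(B',A,\phi')$ be geometric generic points of $Y_j$. Relative to $B$, the point $B'$ is some $gJ_0\in J/J_0$. Then $A$ is a generic point of $Z_j$ which lies on $gZ_j$. So $g\in J_0$, and the two points coincide.

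Let $A$ be a geometric generic point of $X_a^\lambda$. It lies on some component $gZ_j$ of its Rapoport--Zink space, and $gJ_0$ gives a point $B$ of $X_b$. The transcendence degree of $A$ is $d(b)+\dim Z_j$. This forces $B$ to be generic in $X_b$ and $A$ to be generic in $Z_j(B)$, which proves the assertion on images.

Let $\theta$ be the endomorphism of $\Sh_a$, or of $\Sh_b$, defined by the Frobenius isogeny $\cG\to\cG^{(q)}$. It differs from the $q$-Frobenius by the Hecke automorphism of an element of $\QQ_p^\times\times\{1\}$. The Frobenius isogeny of $\XX_\lambda$ is central in $J$. So replacing the generic points $(B,A)$ of $Y_j$ by $(\theta^NB,A)$, or by $(B,\theta^NA)$, amounts to a central translation of $Z_j$.

Let $L$ be the function field of a component of $Y_j$, and let $L_A,L_B\subseteq L$ be the fields of definition of $A$ and $B$. Homomorphisms of abelian varieties descend along purely inseparable extensions. So the two new points are defined over $L_AL^{q^N}$ and $L_BL^{q^N}$ respectively. For large $N$, the first field is $L_A$, because $L/L_A$ is purely inseparable, and the second is separable over $L_B$.
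\end{proof}

This proves Theorem~\ref{T:main}(1). The arguments below work for any choice of the $Z_j$, so they also give the first assertion of Theorem~\ref{T:smooth}.

\begin{proposition}\label{P:factor}
If all components of $C\in\cC(a,a')$ have type $\leq\lambda$, then
\[
C(\mathbf H_a)\subseteq\sum_{\lambda'\leq\lambda}\sum_jY_j^{\lambda',a'}(\mathbf H_{b(\lambda')}).
\]
\end{proposition}

\begin{proof}
By induction, we may assume that $C$ is irreducible of type $\lambda$. Let $(A,A',\phi)$ be a geometric generic point of $C$. Choose components $gZ_k^a$ and $g'Z_j^{a'}$ through $A$ and $A'$. They give points $B$ and $B'$ of $X_b$ and a factorization $A\to B\to B'\to A'$ of $\phi$. The points $B$ and $B'$ are algebraic over each other, and
\[
\dim C=d(b)+\dim Z_k^a+\dim Z_j^{a'}.
\]
Hence $B$ and $B'$ are generic, and $(A,A')$ is generic in $Z_k^a(B)\times Z_j^{a'}(B')$. Let $h\in\cC(b,b)$ be the closure of the point $B\to B'$.

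Consider the fiber product which defines $Y_j^{\lambda,a'}\circ h\circ(Y_k^{\lambda,a})^t$. All of its Newton points are $\leq\lambda$. On the open part with Newton point $\lambda$, the fibers over $h$ have dimension at most $\dim Z_k^a+\dim Z_j^{a'}$, and the generic fiber is irreducible. So this open part has exactly one component of the expected dimension, and none of larger dimension. That component has positive intersection multiplicity, and it is generically finite over $C$. Thus the composite is a positive multiple of $C$ plus components of type $<\lambda$.
\end{proof}

\section{Elementary correspondences}\label{S:loop}

\subsection{Division by $\alpha_p$}\label{S:elementary}
The $p$-th power map of $\Lie\,\cG$ has components
\[
\gamma_i\colon\Lie_i^{(p)}\overset{F}{\hookrightarrow}\cD_{i+1}\longrightarrow\Lie_{i+1}.
\]
A subbundle $L\subseteq\Lie_i$ of rank $r$ with $\gamma_i(L^{(p)})=0$ is the Lie algebra of a unique subgroup of $\cG$ of height one. This subgroup is $\cO$-stable and isomorphic to $\alpha_p\otimes L$. We write $\cG/L$ for the quotient. There is an exact sequence
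\begin{equation}\label{E:Lie}
0\longrightarrow L\longrightarrow\Lie\,\cG\longrightarrow\Lie(\cG/L)\longrightarrow L^{(p)}\longrightarrow0,
\end{equation}
in which $L^{(p)}$ has index $i+1$. So the signature $a'$ of $\cG/L$ is obtained from $a$ by adding $r$ to $a_i$ and subtracting $r$ from $a_{i+1}$. On Dieudonn\'e modules, these are the isogenies which enlarge $M_{i+1}$ by length $r$ and leave the other $M_j$ unchanged.

Let $Z_i^{(r)}(a)$ be the scheme of pairs $(A,L)$. It is the zero scheme of a section of $L^{(p)\vee}\otimes\Lie_{i+1}$ on a Grassmannian bundle over $X_a$. In a first order deformation, $F(L^{(p)})$ is constant. So the derivative of the section on $\Hom(\omega_{i+1},\Lie_{i+1})$ is, up to sign, restriction to $F(L^{(p)})$, which is surjective. Hence $Z_i^{(r)}(a)$ is smooth of dimension
\[
d(a)+r(a_{i+1}-a_i-r)=\tfrac12(d(a)+d(a')).
\]
Let $\sE_i^{(r)}\in\cC(a,a')$ be its class, and put $\sE_i=\sE_i^{(1)}$ and $\sF_i=\sE_i^t$. Composition with $\sE_i^{(r)}$ is computed by the localized top Chern class of the section above \cite[\S14.1]{Fu}.

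The Cartier dual of $\alpha_p\otimes L$ is $\alpha_p\otimes L^\vee$. So $\sF_i$ is obtained by applying the construction of $\sE_i$ to $\cG^\vee$, which has signature $(n-a_j)_j$. The map $\gamma_i$ for $\cG^\vee$ is the transpose of $V\colon\omega_{i+1}\to\omega_i^{(p)}$. Both this $V$ and $\gamma_i$ have kernel isomorphic to $\omega_{i+1}\cap\im F$ and cokernel isomorphic to $\cD_{i+1}/(\omega_{i+1}+\im F)$. At a geometric point,
\begin{equation}\label{E:coker}
\Coker\gamma_i=M_{i+1}/(VM_{i+2}+FM_i).
\end{equation}

We shall use twice that the Frobenius pullback of $\Omega^1_{\mathbb P^{m-1}}$ has top Chern number $m(-p)^{m-1}$.

\begin{proposition}\label{P:relations}
The following identities hold between correspondences with source $X_a$.
\begin{enumerate}
\item $\sE_i\circ\sE_i^{(r-1)}=r(-p)^{r-1}\,\sE_i^{(r)}$.
\item $\sE_i\sF_j=\sF_j\sE_i$ for $i\neq j$.
\item $\sE_i\sF_i-\sF_i\sE_i=(-1)^{h-1}h\,p^{n-1}\cdot\mathrm{id}$, where $h=a_i-a_{i+1}$.
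\end{enumerate}
\end{proposition}

\begin{proof}
(1) The fiber product classifies $(A,L)\in Z_i^{(r-1)}(a)$ together with a line $L'/L\subseteq\Lie_i/L$ killed by the $p$-th power map of $\cG/L$. That map factors through the subbundle $\Lie_{i+1}\subseteq\Lie_{i+1}(\cG/L)$, whose quotient is $L^{(p)}$ by \eqref{E:Lie}. So the fiber product is the bundle of hyperplanes $L\subset L'$ over $Z_i^{(r)}(a)$. The excess bundle is $((L'/L)^\vee\otimes L)^{(p)}$, the Frobenius pullback of the relative cotangent bundle. The formula follows.

(2) The fiber product $P$ which defines $\sE_i\sF_j$ classifies a point $A_0$ with lines $L\subseteq\Lie_i$ and $L'\subseteq\Lie_j$ killed by the $p$-th power map. To first order, the two conditions bear on $\omega_{i+1}$ and $\omega_{j+1}$ respectively. So $P$ is smooth of the expected dimension. By duality, so is the fiber product $P'$ which defines $\sF_j\sE_i$. Sending $(A_0,L,L')$ to the diagram
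\[
\cG(A_0)/L'\longrightarrow\cG(A_0)/(L\oplus L')\longleftarrow\cG(A_0)/L
\]
defines a map $P\to P'$ which preserves the composite quasi-isogeny. The dual construction is its inverse.

(3) The argument of (2) applies for $i=j$ on the locus $L\neq L'$, since $F(L^{(p)})$ and $F(L'^{(p)})$ are independent there. So the difference is supported on the identity correspondence, and its multiplicity may be computed over a dense open subset of $X_a$. By duality we may assume that $m=-h\geq0$.

By \eqref{E:coker}, the locus where $\gamma_i$ is not surjective is the image of the support of $\sF_i$. This has dimension at most $d(a)-m-1$. Over its complement $U$, the term $\sE_i\sF_i$ vanishes, and $\Ker\gamma_i$ has rank $m$. If $m=0$, we are done.

Otherwise let $Z=Z_i^{(1)}(a)|_U$, and put $\cG_1=\cG/L$ on $Z$. By \eqref{E:coker} and \eqref{E:Lie}, the map $\gamma_i$ for $\cG_1$ has cokernel of rank one and kernel $(\Ker\gamma_i)/L^{(p)}$. So the map $\gamma_i$ for $\cG_1^\vee$ has kernel of rank one and cokernel $((\Ker\gamma_i)/L^{(p)})^\vee$. The fiber product which defines $\sF_i\sE_i$ lies in the $\mathbb P^{a_i}$-bundle of lines in $\Lie_i(\cG_1^\vee)$ over $Z$. By what we have just seen, it is the Frobenius neighborhood of the section $L^\vee$, and has degree $p^{a_i}$ over $Z$. Along this section, the excess bundle is
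\[
L^{(p)}\otimes\big((\Ker\gamma_i)/L^{(p)}\big)^\vee.
\]
A geometric fiber of $Z\to U$ is defined by $L^{(p)}\subseteq\Ker\gamma_i$. It is a $\mathbb P^{m-1}$ with multiplicity $p^{n-a_{i+1}}$, on which the excess bundle is the Frobenius pullback of $\Omega^1$. Hence the multiplicity of the identity in $\sF_i\sE_i$ is
\[
p^{a_i}\cdot p^{n-a_{i+1}}\cdot m(-p)^{m-1}=(-1)^{m-1}m\,p^{n-1}.\qedhere
\]
\end{proof}

These correspondences commute with the prime-to-$p$ Hecke operators, so they preserve $H$. On $H_a$, put
\[
\bfe_i=(-1)^{a_i}p^{-\frac{n-1}2}\sE_i,\qquad\bff_i=(-1)^{a_{i+1}}p^{-\frac{n-1}2}\sF_i,\qquad\bfh_i=a_i-a_{i+1}.
\]

\begin{corollary}\label{C:loop}
These operators are the Chevalley generators of an action of $\mathfrak g=\mathfrak{sl}_f(\Qlb[t,t^{-1}])$ on $H$, whose weight spaces are the $H_a$. On $H_a$ we have
\begin{equation}\label{E:divided}
\bfe_i^{(r)}:=\bfe_i^r/r!=(-1)^{ra_i}p^{-r(n-r)/2}\,\sE_i^{(r)}.
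\end{equation}
\end{corollary}

\begin{proof}
Both $\bfe_i\bff_i$ and $\bff_i\bfe_i$ carry the sign $(-1)^{a_i+a_{i+1}-1}$, so $[\bfe_i,\bff_i]=\bfh_i$. Let $i\neq j$. Then $\bff_j$ changes $a_i$ if and only if $i=j+1$, and this is also the condition for $\bfe_i$ to change $a_{j+1}$. So the signs agree, and $[\bfe_i,\bff_j]=0$. The brackets with the $\bfh_i$ are given by the Cartan matrix of type $A_{f-1}^{(1)}$. The Serre relations follow from the representation theory of $\mathfrak{sl}_2$, applied to the finite-dimensional space $\mathrm{End}(H)$. Together with $\sum_i\bfh_i=0$, these relations present $\mathfrak g$ \cite[Theorems~7.4 and~9.11]{Ka}. Finally, Proposition~\ref{P:relations}(1) gives $\sE_i^r=r!\,(-p)^{r(r-1)/2}\sE_i^{(r)}$, which implies \eqref{E:divided}.
\end{proof}

\section{Hecke operators on the $\mu$-ordinary locus}\label{S:ordinary}

Fix $\lambda$ and $b=b(\lambda)$. We write $\equiv$ for equality in $\cC(b,b)$ modulo components of type $<\lambda$.

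\subsection{The Hecke algebra of $J$}\label{S:HJ}
A component of type $\lambda$ is finite over $X_b^\lambda$ for both projections. So a class modulo $\equiv$ is determined by its fibers over the geometric generic points of the source. These fibers are zero-cycles on $J/J_0$, and classes compose as multivalued maps.

To a compactly supported function $h$ on $J_0\backslash J/J_0$, attach the class all of whose generic fibers are $\sum_{g\in J/J_0}h(g)[g]$. This defines a homomorphism from the commutative Hecke algebra $\mathscr H(J,J_0)$ to $\cC(b,b)/{\equiv}$. Its image commutes with the prime-to-$p$ Hecke operators.

Let $T_k^{(r)}\in\mathscr H(J,J_0)$ be the sum of the quotients of $\XX_\lambda$ by the subgroups $\XX_k[p]\otimes U$, where $U\subseteq\FF_q^{n_k}$ has dimension $r$. Put $n_{<k}=\sum_{l<k}n_l$ and
\[
P_k(u)=\sum_{r=0}^{n_k}q^{\,rn_{<k}-r(n-r)/2}\,T_k^{(r)}u^r.
\]

Let $\mathcal T^{(r)}$ be the closure of $T^{(r)}$ in the moduli space, over $W(\Fpb)$, of pairs $(A,C)$ with $C\subseteq\cG[p]$ finite flat and $\cO$-stable. Its special fiber defines an element of $\cC(b,b)$, again denoted by $T^{(r)}$. By specialization, this element acts on $\mathbf H_b$ as the Hecke operator. The next statement is a form of the congruence relation of Wedhorn \cite{We} and Moonen \cite{Mo}. We include a proof, since the exact powers of $q$ matter.

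\begin{proposition}\label{P:congruence}
We have $\sum_rq^{-r(n-r)/2}\,T^{(r)}u^r\equiv\prod_{k=0}^fP_k(u)$.
\end{proposition}

\begin{proof}
Let $B$ be a geometric generic point of $X_b$, with values in a field $\Omega$. The scheme $\mathcal T^{(r)}$ is finite flat over the local ring of the integral model at the image of $B$, which is a discrete valuation ring. So its fiber over $B$ is the specialization of its fiber over any lift of $B$. Choose the lift to $W(\Omega)$ with $p$-divisible group $\tilde\cG=\bigoplus_k\tilde\XX_k^{n_k}$, where $\tilde\XX_k$ is the unique lift of $\XX_k$. Put $\Fil_k=\bigoplus_{l\leq k}\tilde\XX_l^{n_l}$.

After a finite extension of the base, let $C\subseteq\tilde\cG[p]$ be finite flat and $\cO$-stable of order $q^r$. Its generic fiber has graded pieces $\tilde\XX_k[p]\otimes U_k$ for subspaces $U_k\subseteq\FF_q^{n_k}$, of dimension $r_k$ say. The quotient $\tilde\cG/C$ has signature $b$, and $\RZ_b(\lambda)=J/J_0$. So $C_\Omega=\bigoplus_k\XX_k[p]\otimes U'_k$ for subspaces $U_k'$, of dimension $r_k'$ say. We claim that $U_k'=U_k$.

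Let $C_k$ be the closure of the generic fiber of $C\cap\Fil_k$. As $C_{k,\Omega}\subseteq C_\Omega\cap\Fil_k$, we have
\begin{equation}\label{E:partial}
\textstyle\sum_{l\leq k}r_l\leq\sum_{l\leq k}r_l'.
\end{equation}
The degree of $C$ is the valuation of the determinant of $\tilde\cG\to\tilde\cG/C$ on Lie algebras, where $p$ has valuation one. The isogeny in the opposite direction, whose composite with this one is $p$, has rank $\sum_kr_k'(f-k)$ on the Lie algebras of the special fibers. So $\deg C\geq\sum_kr'_k(f-k)$. On the other hand, the degree is additive and does not decrease along a generic isomorphism \cite[\S3]{Fa}. Applying this to the maps $C_k/C_{k-1}\to\tilde\XX_k[p]\otimes U_k$ gives $\deg C\leq\sum_kr_k(f-k)$. Summing \eqref{E:partial} over $0\leq k<f$, we see that all of these inequalities are equalities. Thus $C_{k,\Omega}=C_\Omega\cap\Fil_k$, and the claim follows.

The number of $C$ with given $U_k$ is $q^{\sum_{k<l}r_l(n_k-r_k)}$. Therefore
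\begin{equation}\label{E:T}
T^{(r)}\equiv\sum_{r_0+\dots+r_f=r}q^{\sum_{k<l}r_l(n_k-r_k)}\prod_kT_k^{(r_k)}.
\end{equation}
This is the stated identity, because $r(n-r)=\sum_kr_k(n-r_k)-2\sum_{k<l}r_kr_l$.
\end{proof}

\subsection{Words in the loop algebra}
For $0<k<f$ and $0\leq r\leq n_k$, put
\[
w_{k,r}=\bfe_k^{(r)}\cdot\big(\bfe_{k+1}^{(r)}\bfe_{k+2}^{(r)}\cdots\bfe_{f-1}^{(r)}\big)\cdot\big(\bfe_{k-1}^{(r)}\cdots\bfe_2^{(r)}\bfe_1^{(r)}\big)\cdot\bfe_0^{(r)}.
\]
Every index occurs once, so $w_{k,r}$ preserves signatures. By \eqref{E:divided}, we may view it as an element of $\cC(b,b)$.

\begin{proposition}\label{P:word}
We have $\sum_r(-1)^{r(|b|+k)}w_{k,r}\,u^r\equiv P_k(u)$.
\end{proposition}

\begin{proof}
Let $P$ be the fiber product of the $Z_i^{(r)}$ which occur in $w_{k,r}$, restricted to $X_b^\lambda$. It classifies chains $\cG^0\to\dots\to\cG^f$, and has dimension at least $d(b)$ at every point.

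We first find its geometric points. Let $M\subseteq M'$ be the Dieudonn\'e modules of the two ends. They are points of $J/J_0$, and each $M_i$ is changed exactly once along the chain. So the ends determine the chain. The last step exhibits $M'_{k+1}/M_{k+1}$ as a quotient of $M'_{k+1}/(VM'_{k+2}+FM'_k)$. For $\XX_l$, this space is non-zero only when $l=k$. Hence the composite isogeny has kernel $\XX_k[p]\otimes U$ with $\dim U=r$.

Conversely, every such isogeny comes from a chain. Indeed, describe a group of $\cO$-height one by the set of $i$ with $\omega_i\neq0$. The operation $\sE_i$ applies when this set contains $i+1$ but not $i$, and it replaces $i+1$ by $i$. Starting from $\{1,\dots,k\}$, all steps of the word apply in turn. Thus $\cG^m=\cG'\oplus(\mathbb Y^m)^r$, where $\cG'$ is unchanged along the chain and $\mathbb Y^m$ has $\cO$-height one.

We now bound the tangent spaces. A first order deformation of the chain consists of lifts $\tilde\omega_i^m$ preserved by the isogenies. Fix $i$ with $1\leq i\leq f$. The composite isogeny acts on $\cD_i$ as the identity on the summand of $\cG'$, and as zero on the other summand.
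\begin{itemize}
\item If $i>k$, the composite is injective on $\omega_i^0$. So $\tilde\omega_i^f$ is the image of $\tilde\omega_i^0$, and its preimage is free of rank $b_i+r$. An intermediate lift has rank $b_i$ or $b_i+r$. It is accordingly the image of $\tilde\omega_i^0$ or the preimage of $\tilde\omega_i^f$.
\item If $i\leq k$, the composite is surjective on $\Lie_i$. So $\tilde\omega_i^0$ is the preimage of $\tilde\omega_i^f$, and its image is free of rank $b_i-r$. An intermediate lift has rank $b_i-r$ or $b_i$. It is accordingly the image of $\tilde\omega_i^0$ or the preimage of $\tilde\omega_i^f$.
\end{itemize}
In both cases one lift at one end determines all the others.

Let $I$ be the special fiber of the moduli space of pairs $(A,C)$ in Subsection~\ref{S:HJ}. We have shown that $P$, and $I$ along the image of $P$, have tangent spaces of dimension at most $\sum_ib_i(n-b_i)=d(b)$. So they are smooth of dimension $d(b)$ there, and $P\to I$ is injective and unramified. It follows that the composite of the $\sE_i^{(r)}$ is, modulo $\equiv$, the reduced cycle with the same support as $T_k^{(r)}$.

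The special fiber of $\mathcal T^{(r)}$ is a closed subscheme of $I$, so it contains this reduced cycle with multiplicity one. By \eqref{E:T}, the reduced cycle is therefore $q^{rn_{<k}}T_k^{(r)}$.

It remains to multiply the constants in \eqref{E:divided}. When $\bfe_i^{(r)}$ is applied, the $i$-th entry of the signature is $b_i-r$ for $1\leq i\leq k$, and $b_i$ for the other indices. So the product is $(-1)^{r(|b|+k)}q^{-r(n-r)/2}$.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

\subsection{Evaluation modules}
For $z\in\Qlb^\times$, let $\wedge^k(z)$ be the $k$-th exterior power of the standard representation of $\mathfrak{sl}_f$, on which $\mathfrak g$ acts through $t\mapsto z$. On the standard basis, $\bfe_iv_{i+1}=v_i$ for $0<i<f$, and $\bfe_0v_1=zv_f$. Put
\[
W_\lambda(z_1,\dots,z_n)=\textstyle\bigotimes_{j=1}^n\wedge^{\lambda_j}(z_j).
\]
The factors with $\lambda_j\in\{0,f\}$ are trivial. The highest weight is $b(\lambda)$. The weight $a$ has multiplicity $m_\lambda(a)$, because both multiplicities count the $f\times n$ matrices of zeros and ones with row sums $a_i$ and column sums $\lambda_j$.

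The irreducible finite-dimensional $\mathfrak g$-modules are exactly the tensor products of irreducible $\mathfrak{sl}_f$-modules evaluated at distinct points \cite{Ch,CP}. In particular, an irreducible module of highest weight $b(\lambda)$ is the submodule generated by the highest weight vector of some $W_\lambda(z)$. It is all of $W_\lambda(z)$ if the $z_j$ with $0<\lambda_j<f$ are distinct.

\begin{lemma}\label{L:evaluation}
On the highest weight vector of $W_\lambda(z)$, we have
\[
\sum_r(-1)^{r(k-1)}w_{k,r}\,u^r=\prod_{j:\,\lambda_j=k}(1+z_ju).
\]
\end{lemma}

\begin{proof}
As $\bfe_i^2=0$ on each factor, $\bfe_i^{(r)}$ is the sum of the ways of applying $\bfe_i$ to $r$ different factors. In a non-zero term of $w_{k,r}$, every factor returns to its highest weight. So it receives either all of the letters or none. In the first case the last letter is $\bfe_k$, which forces $\lambda_j=k$. The word then sends $v_1\wedge\dots\wedge v_k$ to $z_j\,v_k\wedge v_1\wedge\dots\wedge v_{k-1}$.
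\end{proof}

\subsection{The Newton filtration}\label{S:filtration}
Assume Hypothesis~\ref{H:p}, and suppose that the $s_j$ are distinct. Choose a total order $\preceq$ on dominant weights which refines dominance, and put
\[
N_{\preceq\lambda}=\sum_{\lambda'\preceq\lambda}\ \sum_{a,j}Y_j^{\lambda',a}(H_{b(\lambda')})\subseteq H.
\]
Define $N_{\prec\lambda}$ similarly, and put $\gr_\lambda=N_{\preceq\lambda}/N_{\prec\lambda}$.

A composite which passes through $X_{b(\lambda')}$ has only components of type $\leq\lambda'$. So by Proposition~\ref{P:factor}, every Hecke equivariant correspondence preserves the filtration. In particular $\gr_\lambda$ is a $\mathfrak g$-module. The same proposition, applied to the identity, shows that the filtration is exhaustive and that $H_b\subseteq N_{\preceq\lambda}$ for $b=b(\lambda)$.

Let $Q_\lambda=(\gr_\lambda)_b$, which is a quotient of $H_b$. By construction, we have Frobenius equivariant surjections
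\begin{equation}\label{E:surj}
\textstyle\sum_jY_j\colon\ Q_\lambda^{\oplus m_\lambda(a)}\longrightarrow(\gr_\lambda)_a.
\end{equation}

Correspondences of type $<\lambda$ act as zero on $Q_\lambda$, so $\mathscr H(J,J_0)$ acts on it. By \eqref{E:Satake} and Proposition~\ref{P:congruence},
\[
\textstyle\prod_kP_k(u)=\prod_j(1+s_ju)\quad\text{on }Q_\lambda.
\]
The scheme of factorizations of a separable polynomial into factors of given degrees is \'etale. Hence $Q_\lambda=\bigoplus_{\nu\in S_n\lambda}Q_\lambda[\nu]$, where
\begin{equation}\label{E:Pk}
P_k(u)=\prod_{j:\,\nu_j=k}(1+s_ju)\quad\text{on }Q_\lambda[\nu].
\end{equation}

\begin{proposition}\label{P:graded}
The maps \eqref{E:surj} are isomorphisms, and every irreducible constituent of $\gr_\lambda$ has highest weight $b(\lambda)$.
\end{proposition}

\begin{proof}
By \eqref{E:surj}, every weight of $\gr_\lambda$ is a weight of $W_\lambda(z)$. So a constituent in which the weight $b$ occurs has highest weight $b$. A composition series contains exactly $\dim Q_\lambda$ such constituents.

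Take one of them, and realize it inside some $W_\lambda(z)$. The $w_{k,r}$ act on its highest weight line by one of their joint eigenvalues on $Q_\lambda$. Compare Lemma~\ref{L:evaluation} with Proposition~\ref{P:word} and \eqref{E:Pk}. We find that, for some $\nu\in S_n\lambda$ and all $0<k<f$,
\[
\{z_j:\lambda_j=k\}=\{(-1)^{|b|+1}s_j:\nu_j=k\}
\]
as multisets. The sign does not depend on $k$, so the $z_j$ with $0<\lambda_j<f$ are distinct. Hence the constituent is all of $W_\lambda(z)$.

It follows that $\dim(\gr_\lambda)_a\geq m_\lambda(a)\dim Q_\lambda$ for every $a$. So \eqref{E:surj} is bijective, and there are no other constituents.
\end{proof}

\begin{lemma}\label{L:Frob}
Frobenius acts on $Q_\lambda[\nu]$ as the scalar $c\,s^\nu$, where $c$ is a value of the central character of $\pi_p$ which does not depend on $\lambda$ or $\nu$.
\end{lemma}

\begin{proof}
Let $\theta$ be as in the proof of Proposition~\ref{P:geometry}. The Frobenius isogeny $\XX_k\to\XX_k^{(q)}$ has kernel $\XX_k[p^{f-k}]$. So the graph of $\theta$ is $\prod_k(T_k^{(n_k)})^{f-k}$. Put $n_{>k}=\sum_{l>k}n_l$. By \eqref{E:Pk}, $T_k^{(n_k)}$ acts on $Q_\lambda[\nu]$ as $q^{n_k(n_{>k}-n_{<k})/2}\prod_{\nu_j=k}s_j$. Moreover,
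\[
\sum_k(f-k)\,n_k(n_{>k}-n_{<k})=\sum_{k<l}(l-k)\,n_kn_l=d(b).
\]
So $\theta_*=q^{d(b)/2}\prod_js_j^{f-\nu_j}$. As $\theta$ has degree $q^{d(b)}$, we get $\theta^*=q^{d(b)/2}\prod_js_j^{\nu_j-f}$.

The $q$-Frobenius differs from $\theta$ by a central Hecke operator, and $\prod_js_j$ is the eigenvalue of the central operator $T^{(n)}$. The Tate twist removes the factor $q^{d(b)/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}(2)}
It remains to split the filtration. The Poincar\'e dual $H^\vee$ of $H$ is the analogous space for the contragredients of $\pi$ and $\xi$, so the results above apply to it. Let $N^{\succeq\lambda}\subseteq H$ be the annihilator of $N_{\prec\lambda}(H^\vee)$. By transposition, it is stable under Frobenius and under all Hecke equivariant correspondences.

Transposition exchanges $\sE_i$ and $\sF_i$. So duality matches the irreducible subquotients of $H$ with those of $H^\vee$ and preserves their weights. By Proposition~\ref{P:graded}, the constituents of $N^{\succeq\lambda}$ and of $H/N_{\prec\lambda}$ have highest weights $b(\lambda')$ with $\lambda'\succeq\lambda$. Those of $N_{\prec\lambda}$ and of $H/N^{\succeq\lambda}$ have $\lambda'\prec\lambda$. Hence $H=N_{\prec\lambda}\oplus N^{\succeq\lambda}$.

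Put $H^\lambda=N_{\preceq\lambda}\cap N^{\succeq\lambda}$. Then $H=\bigoplus_\lambda H^\lambda$ and $H^\lambda\simeq\gr_\lambda$. The summand $H^\lambda$ is the largest submodule all of whose constituents have highest weight $b(\lambda)$, so it does not depend on our choices. It is stable under the $Y_j$ and under Frobenius. The assertions now follow from Proposition~\ref{P:graded} and Lemma~\ref{L:Frob}. \hfill$\Box$

\subsection{Proof of Theorem~\ref{T:main}(3)}
The dominant weights of $r_a$ have a unique minimal element $\lambda_0$. Put $\kappa=\kappa_{b(\lambda_0)}$. We show by induction that $\kappa_{b(\lambda)}=\kappa$ and $[Q_\lambda]=\kappa O_\lambda$ for every dominant weight $\lambda$ of $r_a$. For $\lambda_0$ this is \eqref{E:Kottwitz}. For $\lambda>\lambda_0$ and $b=b(\lambda)$, part (2) and \eqref{E:Kottwitz} give
\[
[Q_\lambda]=\kappa_bO_\lambda+(\kappa_b-\kappa)\sum_{\lambda'<\lambda}m_{\lambda'}(b)\,O_{\lambda'}.
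\]
By genericity, distinct weights give distinct eigenvalues here. So $\kappa_b\geq\kappa$. If $\kappa_b>\kappa$, then Frobenius has more than $\#(S_n\lambda)$ distinct eigenvalues on $Q_\lambda$, contrary to Lemma~\ref{L:Frob}. This completes the induction.

Thus the eigenvalues on $H_a^\lambda$ and $H_b^\lambda$ lie in $O_\lambda$, and the $O_\lambda$ are pairwise disjoint. This identifies these spaces with $H_a^{\Frob=\lambda}$ and $H_b^{\Frob=\lambda}$. Summing over $\lambda$ gives $\kappa_a=\kappa$. \hfill$\Box$

\section{Failure of generic smoothness for $G(U(2,2)\times U(2,2))$}\label{S:counter}

Let $f=2$, $n=4$, $a=(2,2)$, and $\lambda=(2,1,1,0)$. The conjecture in \cite{HTX} allows either ordering $b=(3,1)$ or $b=(1,3)$. We have $d(a)=8$ and $d(b)=6$. The following proposition completes the proof of Theorem~\ref{T:smooth}.

\begin{proposition}
Let $Y$ be an irreducible variety of dimension $7$ over $\Fpb$, with maps to $X_a$ and $X_b$ and an $\cO_D$-linear $p$-isogeny $\phi\colon B\to A$ between the pullbacks of the universal abelian schemes on $X_b$ and $X_a$. If $Y\to X_a$ is birational onto its image, then $Y\to X_b$ is not generically smooth.
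\end{proposition}

\begin{proof}
Suppose that it is. Then the generic Newton point of $Y$ is $\lambda$, and $\dim X_a^\lambda=7$. So there is a closed point $y$ at which $Y\to X_a^\lambda$ is a local isomorphism and $Y\to X_b$ is smooth of relative dimension one. At $y$ we have
\[
\cG(A)=\XX_0\oplus\mathbb S\oplus\XX_2,\qquad\cG(B)=\XX_0\oplus\mathbb S'\oplus\XX_2.
\]
Here $\XX_0$ is multiplicative and $\XX_2$ is \'etale. The groups $\mathbb S$ and $\mathbb S'$ are supersingular, $\mathbb S$ has signature $(1,1)$, and $\mathbb S'$ has signature $(2,0)$ or $(0,2)$. After adjusting the identifications by units, $\phi=(p^u,\phi_0,p^v)$.

Let $R=\Fpb[[t_1,t_2]]$. A deformation of $\cG(A)$ over $R$ with constant Newton point is an $R$-point of $Y$. It thus gives a deformation of $\cG(B)$ to which $\phi$ extends. The groups $\XX_0$, $\mathbb S'$, and $\XX_2$ are rigid, so this deformation of $\cG(B)$ is a successive extension of these constant groups. Recall from Serre--Tate theory that extensions of $\XX_2$ by a connected $p$-divisible $\cO$-module $\mathbb T$ are classified by the group of formal points $\mathbb T(R)$. For constant $\mathbb T$ this group is torsion free, as $R$ is reduced. Note that $\XX_0$, $\mathbb S$, and $\mathbb S^\vee$ all have dimension two. We use three deformations.

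First, take the sum of $\XX_0$ and the extension of $\XX_2$ by $\mathbb S$ given by the universal point $x\in\mathbb S(R)$. The class $x'\in\mathbb S'(R)$ of $\cG(B)/\XX_0$ satisfies $\phi_0x'=p^vx$. So $x'$ is a morphism of formal schemes $\mathbb S\to\mathbb S'$, and a multiple of it is a homomorphism. By torsion freeness it is itself a homomorphism. Thus $p^v\phi_0^{-1}$ is an isogeny.

Second, the Cartier dual argument shows that $p^{-u}\phi_0$ is an isogeny. The composite of these two isogenies is $p^{v-u}$. As $\mathbb S$ and $\mathbb S'$ have different signatures, they are not isomorphic, and so $v>u$.

Third, take the sum of $\mathbb S$ and the extension of $\XX_2$ by $\XX_0$ given by the universal point $x\in\XX_0(R)$. The two extension classes of $\cG(B)$ which involve $\mathbb S'$ are torsion, hence zero. So $\cG(B)$ is the sum of $\mathbb S'$ and the extension with class $p^{v-u}x$. As $v>u$, this deformation is trivial to first order. Hence the differential of $Y\to X_b$ at $y$ kills a space of dimension two, a contradiction.
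\end{proof}

\section{The Tate conjecture at almost all inert primes}\label{S:Tate}

In this section $f=2$ and $a=(1,n-1)$. The Shimura datum and the level are fixed as in Theorem~\ref{T:Tate}, and $p$ varies.

\begin{lemma}\label{L:density}
Let $\rho\colon\mathrm{Gal}(\overline\QQ/E)\to\GL_n(\Qlb)$ be continuous, semisimple, and unramified almost everywhere, and suppose that its image contains a regular unipotent element. Consider the primes $v$ of $E_0$, inert in $E$, for which the ratio of two of the $n$ eigenvalues of $\rho(\Frob_v^2)$ is a root of unity. These primes have density zero.
\end{lemma}

\begin{proof}
The eigenvalues lie in extensions of $\QQ_\ell$ of bounded degree, so such a root of unity has order dividing a fixed integer $N$. Let $\Gamma$ be the Zariski closure of the image of $\mathrm{Ind}_E^{E_0}\rho$. Its identity component $\Gamma^\circ$ is reductive, and $\rho$ is an algebraic representation of a subgroup $\Gamma_E$ of index two. Let $\Sigma$ be the set of $g\in\Gamma\smallsetminus\Gamma_E$ such that $\rho(g^{2N})$ has a repeated eigenvalue. It is closed and invariant under conjugation. By the Chebotarev theorem for $\ell$-adic Lie groups \cite{Se}, it suffices to show that $\Sigma$ contains no connected component of $\Gamma$.

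Some unipotent element of $\Gamma^\circ$ has regular image under $\rho$. The regular unipotent class of $\Gamma^\circ$ is dense in its unipotent variety, so it also has regular image. Hence, if $\varphi\colon\mathrm{SL}_2\to\Gamma^\circ$ is a principal homomorphism, then $\rho\circ\varphi$ is irreducible.

Principal homomorphisms are conjugate under $\Gamma^\circ$, so every component of $\Gamma$ contains an element $g_0$ which centralizes $\varphi$. By Schur's lemma, $\rho(g_0^2)$ is scalar. Then $g_0\,\varphi(\mathrm{diag}(t,t^{-1}))$ is not in $\Sigma$ for general $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Tate}}
Only finitely many $\pi$ contribute to the cohomology with constant coefficients. For each of them, the component at $w$ is a character of $D_w^\times$. By the base change of Clozel and Labesse \cite[Appendice~A]{La} and the Jacquet--Langlands correspondence \cite{Ba}, $\pi$ transfers to a discrete automorphic representation $\Pi$ of $\GL_n(\AAA_E)$, compatibly at the primes split in $E_0$; compare \cite[Theorems~VI.1.1 and~VI.2.1]{HT}. So $\Pi_w$ is a character or a twist of the Steinberg representation.

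In the first case $\Pi$, and hence $\pi$, is one-dimensional by strong approximation. The contribution of such $\pi$ is spanned by products of Chern classes of automorphic bundles on the connected components. It is algebraic, and Frobenius acts on it semisimply.

In the second case $\Pi$ is cuspidal, and $\pi$ contributes only in the middle degree \cite[Theorem~2.6]{HTX}. The Galois representation of $\Pi$ contains a regular unipotent element in its image, by local--global compatibility at $w$ \cite{TY}; for this step we use a coefficient prime not divisible by $w$. By Lemma~\ref{L:density}, for $p$ outside a set of density zero, no ratio $s_i/s_j$ with $i\neq j$ is a root of unity, for any of these $\pi$.

For such $p$ we apply Theorem~\ref{T:main}(2). The dominant weights of $r_a$ are $\lambda_0=(1,\dots,1)$ and $\lambda_1=(2,1,\dots,1,0)$, so $H_a=H_a^{\lambda_0}\oplus H_a^{\lambda_1}$, with semisimple Frobenius. The central character of $\pi$ has finite order, because $\xi$ is trivial. So the eigenvalues on $H_a^{\lambda_1}$ are ratios $s_i/s_j$ with $i\neq j$, up to roots of unity, and this summand contains no Tate classes. Finally, $X_{b(\lambda_0)}$ is zero-dimensional, so $H_a^{\lambda_0}$ lies in the span of the classes of the irreducible components of the $Y_j$. Thus all Tate classes over $\Fpb$ are algebraic. Taking Galois invariants gives the statement over every finite extension of $\FF_{p^2}$. \hfill$\Box$

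\end{document}
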